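\documentclass[11pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm,algorithm,hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{claim}{Claim}[section]

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\ba}{\mathbf{a}}
\DeclareMathOperator{\rk}{rank}

\title{Efficient reconstruction of random constant depth\\ arithmetic formulas of high degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give polynomial time algorithms that recover a random arithmetic formula of constant depth from black-box access to its output. The formula has alternating layers of addition and multiplication gates, gates in one layer have the same fan-in, and the leaves are random affine (or linear) forms in $n$ variables. The field is $\Q$ or a finite field of large characteristic. For all constants $c$ and $\Delta$ we prove the following.
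\begin{itemize}
\item $[$Depth three$]$: A sum of $k\le n^c$ products of $d\le n^c$ random affine forms can be recovered in polynomial time, once $d$ exceeds a constant depending on $c$.
\item $[$Constant depth$]$: A random formula of product-depth $\Delta$ with all fan-ins at most $n^c$ can be recovered in polynomial time, once the fan-ins of its multiplication gates exceed a constant depending on $c$ and $\Delta$.
\end{itemize}
The best earlier algorithm for depth three and large top fan-in, due to Kayal and Saha (STOC 2019), needs $d\le\sqrt n/3$. Our degree and top fan-in can both be any fixed power of $n$. The second result solves, for regular formulas with wide multiplication gates, the problem of learning random low-depth formulas posed by Amireddy, Garg, Kayal, Saha and Thankey. The algorithms factor one minor of a matrix of partial derivatives, and the inputs of the top multiplication gates turn out to be its factors of high multiplicity.
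\end{abstract}

\section{Introduction}

The reconstruction problem asks us to find a small arithmetic circuit for a polynomial that we can only evaluate. It is hard in the worst case already at depth three, where finding a smallest set-multilinear circuit means computing tensor rank \cite{Has90}. Worst-case algorithms for sums of products of linear forms have therefore concentrated on constant top fan-in \cite{Shp09,KS09,SS25,SSV25}. For larger top fan-in one studies the average-case problem:

\emph{A formula of known shape has random affine forms at its leaves. Given black-box access to the polynomial it computes, find the formula.}

Gupta, Kayal and Qiao \cite{GKQ14} solved this for complete binary trees of alternating gates. The first result for general products of linear forms under a wide addition gate is due to Kayal and Saha \cite{KS19}. They recover a sum of $k$ products of $d$ random linear forms in $n$ variables when $n\ge(3d)^2$ and $k\le(n/3d)^{d/3}$. Garg, Kayal and Saha \cite{GKS20} developed this method into a general scheme for turning lower bounds into learning algorithms. The scheme has been applied to sums of powers of low degree polynomials \cite{GKS20} and to generalized depth three circuits \cite{BGKS22}, in both cases with $n\ge d^2$. At larger depth, the equivalence test for read-once formulas \cite{GST23} learns formulas whose leaves are linearly independent, so it needs as many variables as leaves.

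There is a reason for these restrictions on the degree. The algorithm of \cite{KS19} rests on the partial derivative lower bound for homogeneous depth three circuits \cite{NW97}, and that argument breaks down when a product has more factors than there are variables. Sums of products of $\mathrm{poly}(n)$ affine forms are the general, \emph{non-homogeneous}, depth three circuits. Over large fields, superpolynomial lower bounds for them and for all constant depths came only with the work of Limaye, Srinivasan and Tavenas \cite{LST21}. Amireddy, Garg, Kayal, Saha and Thankey \cite{AGKST22} pointed out that it is unclear how to use that proof for learning, because it passes through set-multilinear circuits. They gave another proof, and asked for efficient algorithms that learn random low-depth homogeneous formulas (Problem 3 in \cite{AGKST22}). This leaves two questions.

{\bf (Q1)} Can random depth three circuits be reconstructed in polynomial time when the degree and the top fan-in are arbitrary polynomials in $n$? {\bf (Q2)} Can this be done at every constant depth? We answer both affirmatively, in the model described next.

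\subsection{Our Results}

\paragraph{Notation and conventions:} The field $\F$ is $\Q$ or a finite field. Coefficients of leaves are drawn independently and uniformly from a finite set $S\subset\F$. The number $b$ bounds the bit length of the elements of $S$, and is $\lceil\log|\F|\rceil$ for finite $\F$. A black-box over a finite field may be queried over an extension field. To \emph{recover} a formula is to output a formula for the same polynomial that differs from it only by reordering the children of gates and rescaling leaves.

\begin{theorem}[Depth three reconstruction]\label{thm:three}
For every $c\ge1$ there are constants $m_0,n_0,C$ and a randomized algorithm with the following property. Let $n\ge n_0$, $2\le k\le n^c$ and $m_0\le d\le n^c$, and let $\mathrm{char}(\F)$ be $0$ or larger than $n^C$. Let
\[
f=\sum_{i=1}^k\prod_{j=1}^d\ell_{ij},
\]
where the $\ell_{ij}$ are random affine forms, or random linear forms, in $n$ variables. With probability at least $1-n^C/|S|$ over the $\ell_{ij}$, the following holds. Given $n,k,d,b$ and black-box access to $f$, the algorithm runs in time $(nb)^{O(1)}$ and recovers the circuit with probability at least $1-2^{-n}$.
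\end{theorem}

A regular formula of \emph{shape} $(w_1,\ldots,w_{2\Delta})$ has $2\Delta$ layers of gates above its leaves. The gates in layer $j$ have fan-in $w_j$. They multiply for odd $j$ and add for even $j$ (Definition \ref{def:formula}).

\begin{theorem}[Constant depth reconstruction]\label{thm:const}
For all $c,\Delta\ge1$ there are constants $m_0,n_0,C$ and a randomized algorithm with the following property. Let $n\ge n_0$, let $\mathrm{char}(\F)$ be $0$ or larger than $n^C$, and suppose that
\begin{equation}\label{eq:shape}
m_0\le w_j\le n^c\quad(j\text{ odd}),\qquad 2\le w_j\le n^c\quad(j\text{ even}).
\end{equation}
Let $f$ be computed by a regular formula of shape $(w_1,\ldots,w_{2\Delta})$ whose leaves are random affine forms, or random linear forms, in $n$ variables. With probability at least $1-n^C/|S|$ over the leaves, the following holds. Given $n,b$, the shape and black-box access to $f$, the algorithm runs in time $(nb)^{O(1)}$ and recovers the formula with probability at least $1-2^{-n}$.
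\end{theorem}

We make a few remarks on the scope of these theorems.
\begin{itemize}
\item The inputs on which the algorithms can fail lie in the zero set of one non-zero polynomial of degree at most $n^C$ in the leaf coefficients. So the theorems also hold in the non-degenerate sense of \cite{KS19,GKS20}, and for random perturbations of any fixed formula of the given shape.
\item Some lower bound on $d$ is necessary in Theorem \ref{thm:three}. If $d<c$ and $k=\lfloor n^c\rfloor$, the circuit has far more parameters than $f$ has coefficients.
\item The exponent of the running time depends on $c$ and $\Delta$, and we do not optimize it. Where the algorithm of \cite{KS19} applies, it has the advantage of an absolute exponent.
\item We do not treat small characteristic, or formulas whose gates in one layer have different fan-ins.
\end{itemize}

The proofs rest on two structural results. For these, take linear leaves and write
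\begin{equation}\label{eq:top}
f=T_1+\cdots+T_k,\qquad T_i=g_{i1}\cdots g_{im},\qquad k=w_{2\Delta},\quad m=w_{2\Delta-1},
\end{equation}
and let $d$ be the degree of the formula. A \emph{frame} of order $D$ (Definition \ref{def:frame}) specifies a matrix $M(f)$ of partial derivatives of order $D$. Let $u$ be the largest possible rank of $M(T_i)$. Informally, the frame is \emph{good} (Definition \ref{def:good}) if the matrix is much larger than $u$ and the rank of $M(T_i)$ falls to at most $u/10$ wherever $T_i$ vanishes. We use two \emph{test minors} $P(f)$ and $Q(f)$ of $M(f)$ (Definition \ref{def:minors}), of sizes
\[
R=\lceil(k-0.1)u\rceil\qquad\text{and}\qquad R'=\lceil(k-1.1)u\rceil .
\]
For a polynomial $g$, let $\overline g=g(x_1,x_2,x_3,0,\ldots,0)$.

\begin{proposition}\label{prop:minors}
Fix a shape with all fan-ins at least $2$ and $m\ge3$, and a good frame of order $D<d$. Let $\mathrm{char}(\F)$ be $0$ or larger than $Rd$. Then the test minors exist. Moreover, there is a non-zero polynomial $\Theta$ of degree $(Rd)^{O(1)}$ in the leaf coefficients such that every formula with $\Theta\ne0$ satisfies the following.
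\begin{enumerate}
\item The $g_{ij}$ are absolutely irreducible, pairwise non-proportional and non-zero at $(1,0,\ldots,0)$. The $T_i$ are linearly independent.
\item $P(f)\ne0$, and its irreducible factors of multiplicity greater than $u/2$ are exactly the $g_{ij}$.
\item Two distinct members $g,g'$ of $\{g_{ij}\}$ belong to different gates $T_i$ if and only if $\overline g$, $\overline{g'}$ and $\overline{Q(f)}$ have a common non-zero zero over the algebraic closure of $\F$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:frames}
For all $c,\Delta\ge1$ there are $D_0,m_0,n_0$ such that, for $n\ge n_0$ and $\mathrm{char}(\F)$ equal to $0$ or larger than $D_0$, every shape satisfying \eqref{eq:shape} has a good frame of order at most $D_0$.
\end{proposition}

\subsection{Ideas behind the algorithms}

\subsubsection{Theorems \ref{thm:three} and \ref{thm:const}: Key ideas for Algorithms \ref{alg:split} and \ref{alg:full}}

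The Hessian of $y_1\cdots y_d$ has rank $d$ at a general point, but rank at most $2$ on the hyperplane $y_1=0$. A good frame gives the same behaviour for the gates $T_i$. Each gate that is non-zero at a point contributes about $u$ to the rank of $M(f)$ there, and each gate that vanishes contributes little. Thus the rank is about $ku$ at a general point, and at most about $(k-1)u$ on the hypersurface $g_{ij}=0$. A minor of size close to $ku$ is then divisible by a high power of every $g_{ij}$, and black-box factorization finds these polynomials. On the common zeros of two of them we lose one gate or two, and a smaller minor tells the cases apart. This sorts the $g_{ij}$ into gates. Each $g_{ij}$ is a random formula of smaller depth, so we recurse.

\paragraph{Comparison with earlier algorithms:} The scheme of \cite{KS19,GKS20} needs the spaces of derivatives of the $T_i$ to form a direct sum, and needs this decomposition to be unique. We use neither property, since it is enough that ranks add approximately. Factoring the Hessian determinant is due to Kayal \cite{Kay11} and is the main tool of \cite{GST23}. In those works different gates depend on independent sets of linear forms. Examining the common zeros of two factors, to decide whether they lie in different gates, is a step in Sinha's algorithm for top fan-in two \cite{Sin22}. There one checks whether the non-linear part of $f$ vanishes, while we check a minor of $M(f)$.

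\subsubsection{Proposition \ref{prop:minors}: Key ideas}

A product of general linear groups acts irreducibly on the rows of $M$, and also on its columns, and it can move each gate separately. This makes the ranks of generic gates nearly additive. The main issue is that $P(f)$ has other factors, which we cannot describe. We bound their multiplicities by counting degrees in the coefficients of a single leaf. The minor has degree at most $u$ in these coefficients. The power of the $g_{ij}$ above that leaf already uses $0.8u$, so any other factor involving the leaf has multiplicity at most $0.2u$.

\subsubsection{Proposition \ref{prop:frames}: Key ideas}

Following \cite{LST21}, we take derivatives in disjoint blocks of variables of two different sizes. A lower bound proof only needs to bound the rank of a gate from above. We must compare two ranks, so we determine the generic rank in every layer up to a constant factor. The answer is a max--min recursion on $\N^2$. When the logarithms of the block sizes are in the golden ratio, the recursion can be solved in terms of Fibonacci vectors. We tune the block sizes so that the solution has a corner along one such vector and stays below full rank there. In that direction the maximum rank needs the full fan-in of the top multiplication gate. When a factor vanishes, it must be differentiated by itself, and the rank drops.

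\section{Preliminaries}

\subsection{Notations and definitions}

Let $[n]=\{1,\ldots,n\}$ and $\N=\{0,1,\ldots\}$. Let $\K$ be the algebraic closure of $\F$, let $\bx=(x_1,\ldots,x_n)$, and let $e_1,\ldots,e_n$ be the unit vectors of $\K^n$. We put $J=2\Delta-1$, so that the $T_i$ in \eqref{eq:top} lie in layer $J$.

\begin{definition}[Regular formula]\label{def:formula}
Fix a shape $(w_1,\ldots,w_{2\Delta})$. A gate in layer $0$, or \emph{leaf}, is a linear form. A gate in layer $j\ge1$ is a product ($j$ odd) or a sum ($j$ even) of $w_j$ gates in layer $j-1$. A regular formula is a gate in layer $2\Delta$. Its degree is $d=w_1w_3\cdots w_J$. In the \emph{generic} formula, all leaf coefficients are distinct indeterminates, denoted together by $\ba$.
\end{definition}

Affine leaves reduce to linear leaves. Homogenizing every leaf with a new variable $x_0$ gives a formula of the same shape, with the same coefficients, that computes $x_0^df(\bx/x_0)$. We can evaluate this polynomial directly when $x_0\ne0$, and by interpolation when $x_0=0$. From now on all leaves are linear.

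\begin{definition}[Frame]\label{def:frame}
A frame of order $D$ is a list of disjoint non-empty \emph{blocks} $X_1,\ldots,X_D\subset\{x_4,\ldots,x_n\}$, each declared a row block or a column block. All row blocks have one size and all column blocks have one size. For $B\subset[D]$, the matrix $M_B(f)$ has a row for every choice of one variable from each row block in $B$, and a column for every such choice from the column blocks in $B$. Its entry is the partial derivative of $f$ with respect to the $|B|$ chosen variables. In particular $M_\emptyset(f)=(f)$. Let $N(B)$ be the smaller of the two dimensions of $M_B$. We write $M=M_{[D]}$ and $N=N([D])$.
\end{definition}

\begin{definition}[Jets]
Let $V_s$ be the $\K$-span of $X_s$. Let $\A$ be the polynomial ring over $\K$ in the block variables, modulo all products of two variables (equal or not) from one block. Then
\[
\A=\bigoplus_{B\subset[D]}V_B,\qquad V_B=\bigotimes_{s\in B}V_s .
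\]
We view an element of $V_B$ as a matrix with the index sets of $M_B$, and write $Y_B$ for the $V_B$-component of $Y\in\A$. The \emph{jet} of $f$ at $\xi\in\K^n$ is the element of $\A$ obtained by substituting $\xi_i+x_i$ for each block variable $x_i$, and $\xi_i$ for each other variable. Its $V_B$-component is $M_B(f)(\xi)$.

Put $\X_0=\K\oplus V_1\oplus\cdots\oplus V_D$. Let $\X_j$ be the set of products ($j$ odd) or sums ($j$ even) of $w_j$ elements of $\X_{j-1}$, and define
\[
r_j(B)=\max\{\rk Y_B: Y\in\X_j\}.
\]
\end{definition}

For disjoint $B,B'$, the multiplication $V_B\times V_{B'}\to V_{B\cup B'}$ is the Kronecker product, so it multiplies ranks. If $B$ and $B'$ meet, it is zero. The group $\Gamma=\prod_s GL(V_s)$ acts on $\A$, and we call $\gamma Z$, for $\gamma\in\Gamma$, a \emph{translate} of $Z$.

\begin{lemma}\label{lem:jets}
The following hold for every $j$.
\begin{enumerate}
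\item $\X_j$ contains $\K$ and is closed under scalar multiplication. It is stable under every endomorphism of $\A$ induced by linear maps $V_s\to V_s$.
\item The jet at $\xi$ of a gate in layer $j$ over $\K$ lies in $\X_j$. If $(\xi_1,\xi_2,\xi_3)\ne0$, every element of $\X_j$ is such a jet.
\item If a gate $g$ in layer $j$ and a point $\xi$ are defined over any field containing $\K$, then $\rk M_B(g)(\xi)\le r_j(B)$. For odd $j$ the same bound holds for a product of $w_j-1$ gates in layer $j-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part 1 is immediate by induction. Taking jets is a ring homomorphism, so Part 2 reduces to leaves. There it holds because $x_1,x_2,x_3$ lie in no block, and their coefficients can be used to set the value at $\xi$. Over $\K$, Part 3 follows from Part 2 and $1\in\X_{j-1}$. Hence the relevant minors vanish identically in $(\bx,\ba)$, and the bound holds over every extension.
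\end{proof}

\begin{definition}[Good frame]\label{def:good}
Put
\[
u=r_J([D]),\qquad u'=\sum_{\emptyset\ne B\subset[D]}r_{J-1}(B)\,r_J([D]\setminus B).
\]
The frame is good if $u\ge1$, $u'\le u/10$ and $k^2u\le N/10$.
\end{definition}

\begin{definition}[Test minors]\label{def:minors}
Consider $M(T_1+\cdots+T_k)(e_1)$ for the generic formula, as a matrix over $\K(\ba)$. Select $R$ independent rows greedily in lexicographic order. Then select $R$ independent columns of these rows in the same way. For any polynomial $f$, let $P(f)$ be the minor of $M(f)$ in this position. Define $Q(f)$ likewise, using the size $R'$ and the matrix $M(T_1+\cdots+T_{k-1})(e_1)$.
\end{definition}

\subsection{Known results}

\begin{lemma}[\cite{Sch80,Zip79}]\label{lem:sz}
A non-zero polynomial of degree $t$ vanishes with probability at most $t/|S|$ at a point whose coordinates are independent and uniform in $S$.
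\end{lemma}

\begin{lemma}[Black-box factorization, \cite{KT90}]\label{lem:kt}
There is a randomized algorithm that, given a black-box for a non-zero $n$-variate polynomial of degree at most $t$ over $\Q$ or a finite field, constructs black-boxes for scalar multiples of its irreducible factors and finds their multiplicities. With probability at least $1-\varepsilon$ the multiplicities are correct and the black-boxes are correct on all inputs. The construction, and each later evaluation, takes a number of steps and queries polynomial in $n$, $t$, $\log(1/\varepsilon)$ and the bit lengths of the coefficients and of the evaluation point.
\end{lemma}

\begin{lemma}[Resultants, Chapter 3 of \cite{CLO05}]\label{lem:res}
For $t_1,t_2,t_3\ge1$ there is a polynomial $\mathrm{Res}$ of degree $t_1t_2+t_1t_3+t_2t_3$ in the coefficients of three ternary forms of degrees $t_1,t_2,t_3$ that vanishes exactly when the forms have a common non-zero zero in $\K^3$. They have no such zero exactly when their ideal contains all forms of degree $t_1+t_2+t_3-2$.
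\end{lemma}

The next lemma follows from a bound on the intersection of a subspace with a generic translate of another in an irreducible representation. Versions of that bound appear in \cite{JS26} over $\mathbb C$ and in \cite{VZ26} for finite groups. Appendix \ref{app:translates} has a full proof of the form we need.

\begin{lemma}\label{lem:translates}
For all $A,Z\in V_B$ there is $\gamma\in\Gamma$ with
\[
\rk(A+\gamma Z)\ge\rk A+\rk Z\cdot\Big(1-\frac{2\rk A}{N(B)}\Big).
\]
Consequently, for every integer $v\ge1$, some sum of at most $v$ translates of $Z$ has rank at least $\frac14\min(v\rk Z,N(B))$.
\end{lemma}

\section{Depth Three Reconstruction: Proof of Theorem \ref{thm:three}}

Algorithm \ref{alg:split} recovers the top two layers of a formula of any constant depth. At depth three this is the whole circuit. We take $D_0,m_0,n_0$ from Proposition \ref{prop:frames}, and enlarge $m_0$ so that $m_0>\max(D_0,2)$. For a good frame of order at most $D_0$ we have $Rd\le n^{D_0+c\Delta}$. So Proposition \ref{prop:minors} applies once $C\ge D_0+c\Delta$.

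Frames of order at most $D_0$ are described, up to renaming variables, by the numbers and sizes of their row and column blocks. Fix one frame for each of these $O(n^2)$ descriptions, and fix an ordering of them. We always use the first good frame. Thus the polynomial $\Theta$ depends only on $n$, the field and the shape.

All random choices of the algorithm are made from a set of size $2^{n^{O(1)}}$, taken in one fixed extension field when $\F$ is finite.

\begin{algorithm}[ht]
\caption{Recovering the top two layers}\label{alg:split}
\textbf{Input -} Black-box access to $f$, the integers $n,b$, the shape.\\
\textbf{Output -} Black-boxes $\hat g_{ij}$ and scalars $c_i$ with $f=\sum_ic_i\prod_j\hat g_{ij}$.
\begin{enumerate}
\item For each frame in the list, compute the numbers $r_j(B)$ by evaluating $M_B$ at $e_1$ on gates with freshly chosen random leaves. Select the first good frame. Find the positions of the test minors by running the selection in Definition \ref{def:minors} on such random gates.
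\item Simulate a black-box for $P(f)$ and factor it using Lemma \ref{lem:kt}. Keep the factors of multiplicity greater than $u/2$, and scale each to have value $1$ at $e_1$.
\item Interpolate $\overline{Q(f)}$, and $\overline g$ for each kept factor $g$. Put distinct factors $g,g'$ in the same class if $\overline g,\overline{g'},\overline{Q(f)}$ have no common non-zero zero. Call the classes $\{\hat g_{i1},\ldots,\hat g_{im}\}$, $i\in[k]$.
\item Evaluate the equation $f=\sum_ic_i\prod_j\hat g_{ij}$ at $k$ random points and solve for the $c_i$. {\bf Return} the $\hat g_{ij}$ and the $c_i$.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:correct}
Suppose the input is a non-zero scalar multiple of the output of a formula with $\Theta\ne0$. With probability at least $1-2^{-2n}$, Algorithm \ref{alg:split} returns black-boxes for the polynomials $g_{ij}/g_{ij}(e_1)$, correctly grouped, and the correct scalars.
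\end{lemma}
\begin{proof}
By Lemma \ref{lem:jets}(2), $r_j(B)$ is the rank of $M_B$ at $e_1$ for a generic gate in layer $j$. By Lemma \ref{lem:sz}, random leaves attain it with high probability. The greedy selection also returns the generic answer whenever the generically selected minor stays non-zero, because specialization cannot increase the rank of an initial segment of rows or columns. So Step 1 is correct with high probability.

Scaling $f$ only scales $P(f)$ and $Q(f)$. Parts 1 and 2 of Proposition \ref{prop:minors} show that Step 2 yields exactly the $g_{ij}/g_{ij}(e_1)$. Part 3 shows that Step 3 groups them correctly. Since the $T_i$ are linearly independent, the determinant of their values at $k$ generic points is a non-zero polynomial. Hence the system in Step 4 is non-singular with high probability. There are $n^{O(1)}$ possible failures, and each has probability at most $2^{-3n}$ for a suitable sample set. A union bound finishes the proof.
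\end{proof}

\begin{lemma}\label{lem:time}
Algorithm \ref{alg:split} uses $(nb)^{O(1)}$ steps and queries. Evaluating one of its output black-boxes takes a number of steps and queries polynomial in $n$, $b$ and the bit length of the point.
\end{lemma}
\begin{proof}
A formula of the given shape has $n^{O(1)}$ leaves and degree $n^{O(1)}$. Each matrix $M_B$ has at most $n^{D_0}$ entries. One entry is evaluated at a point by interpolation in at most $D_0$ variables, using at most $(d+1)^{D_0}$ queries. So Step 1 takes polynomial time, and so does each evaluation of $P(f)$ or $Q(f)$. These minors have degree at most $Rd$, and over $\Q$ their coefficients have polynomial bit length. Lemma \ref{lem:kt} now covers Step 2 and the output black-boxes. Step 3 consists of interpolation in three variables and, by the last sentence of Lemma \ref{lem:res}, one rank computation of polynomial size for each pair. Step 4 solves one linear system.
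\end{proof}

For Theorem \ref{thm:three} take the shape $(d,k)$. The $\hat g_{ij}$ are then linear forms over $\F$, and we read their coefficients at $e_1,\ldots,e_n$. Multiplying $\hat g_{i1}$ by $c_i$ gives the circuit. Enlarge $C$ so that $\deg\Theta\le n^C$. By Lemma \ref{lem:sz}, $\Theta\ne0$ with probability at least $1-n^C/|S|$. \qed

\section{Constant Depth Reconstruction: Proof of Theorem \ref{thm:const}}

Choose the constants large enough for all product-depths $1,\ldots,\Delta$.

\begin{algorithm}[ht]
\caption{Constant depth reconstruction}\label{alg:full}
\textbf{Input -} Black-box access to $f$, the integers $n,b$, a shape $(w_1,\ldots,w_{2\Delta})$ with $\Delta\ge0$.\\
\textbf{Output -} A regular formula of this shape.
\begin{enumerate}
\item If $\Delta=0$, {\bf Return} the linear form $\sum_if(e_i)x_i$.
\item Run Algorithm \ref{alg:split} to obtain the $\hat g_{ij}$ and the $c_i$.
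\item Run this algorithm on every $\hat g_{ij}$ with the shape $(w_1,\ldots,w_{2\Delta-2})$.
\item Assemble $\sum_ic_i\prod_j\hat g_{ij}$, push the scalars down to the leaves, and {\bf Return} the result.
\end{enumerate}
\end{algorithm}

Every addition gate is the root of a regular formula, which has its own polynomial $\Theta$. Let $\Theta^*$ be the product of these polynomials over all addition gates. It is non-zero, and its degree is at most $n^C$ once $C$ is large enough. By Lemma \ref{lem:sz}, $\Theta^*\ne0$ with probability at least $1-n^C/|S|$.

Assume $\Theta^*\ne0$. As long as no call has failed, each recursive call receives a non-zero multiple of the output of a gate of the hidden formula. So Lemma \ref{lem:correct} applies to it. There are $n^{O(1)}$ calls, hence all succeed with probability at least $1-2^{-n}$, and then the formula is recovered. Each polynomial passed down is a gate of the hidden formula divided by its value at $e_1$, so its coefficients have polynomial bit length. By Lemma \ref{lem:time}, the cost of a query grows polynomially at each of the $\Delta$ levels of recursion. The total time is $(nb)^{O(1)}$. \qed

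\section{Proof of Proposition \ref{prop:minors}}

Let $\delta=d/m$ be the degree of the $g_{ij}$. We will often use that a gate can be specialized to any product of the right number of linear forms, by setting all but one child of every addition gate to zero.

\subsection{The rank of $M(f)$}

\begin{lemma}\label{lem:additive}
The test minors exist. For every $\xi$ with $(\xi_1,\xi_2,\xi_3)\ne0$, some formula $f$ over $\K$ has $P(f)(\xi)\ne0$, and some sum $f'$ of $k-1$ gates in layer $J$ has $Q(f')(\xi)\ne0$.
\end{lemma}
\begin{proof}
Take $Y\in\X_J$ such that $Z=Y_{[D]}$ has rank $u$. By Lemma \ref{lem:jets}, every translate of $Z$ equals $M(T)(e_1)$ for some gate $T$ in layer $J$. A sum of $i$ translates has rank at most $iu$. By Lemma \ref{lem:translates}, a suitable further translate increases its rank by at least $u-2iu^2/N$. So for $l\le k$, some sum of $l$ translates has rank at least
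\[
lu-l(l-1)u^2/N\ge(l-0.1)u .
\]
Taking $l=k$ and $l=k-1$ shows that the test minors exist. By Lemma \ref{lem:jets}(2), the same jets occur at $\xi$ as at $e_1$, which gives the second statement.
\end{proof}

\begin{lemma}\label{lem:drop}
Let a formula $f$ and a point $\xi$ be defined over a field containing $\K$. If $\nu$ of the gates $T_i$ vanish at $\xi$, then $\rk M(f)(\xi)\le(k-0.9\nu)u$.
\end{lemma}
\begin{proof}
Suppose $T_i=gH$, where $g$ is a child of $T_i$ with $g(\xi)=0$ and $H$ is the product of the other children. The product rule gives
\[
M(T_i)(\xi)=\sum_{B\subset[D]}M_B(g)(\xi)\otimes M_{[D]\setminus B}(H)(\xi).
\]
The term with $B=\emptyset$ is zero. By Lemma \ref{lem:jets}(3) the rank is therefore at most $u'\le u/10$. Each of the other gates contributes at most $u$.
\end{proof}

\subsection{The factors of the generic minor}

In this subsection $f$ is the generic formula, and we work in the unique factorization domain $\K[\bx,\ba]$. The \emph{degree in a leaf} is the total degree in the $n$ coefficients of that leaf. Put $G=\prod_{i,j}g_{ij}$ and $\mu=\lceil0.8u\rceil$.

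\begin{lemma}\label{lem:generic}
We have $P(f)=G^\mu E$, where $E\ne0$ and every prime factor of $E$ has multiplicity at most $u/5$ in $E$.
\end{lemma}
\begin{proof}
The polynomial $G$ has degree exactly $1$ in every leaf. A repeated prime factor of $G$ would therefore lie in $\K[\bx]$. It would divide every specialization of $G$, including a power of $x_1$ and a power of $x_2$. This is impossible, so $G$ is squarefree.

Let $\pi$ be a prime factor of $G$. Apply Lemma \ref{lem:drop} with $\nu=1$ over the fraction field of $\K[\bx,\ba]/(\pi)$. It shows that $M(f)$ has rank at most $(k-0.9)u$ modulo $\pi$. So the $R\times R$ submatrix defining $P(f)$ has corank at least $\mu$ modulo $\pi$. Its Smith normal form over the localization at $\pi$ shows that $\pi^\mu$ divides $P(f)$. Hence $P(f)=G^\mu E$, and $E\ne0$ by Lemma \ref{lem:additive}.

Now fix a leaf, say below $T_i$. Write $M(f)=M(T_i)+M(f-T_i)$. Expand $P(f)$ as a signed sum of products of a minor of $M(T_i)$ and a complementary minor of $M(f-T_i)$. The second matrix does not involve the leaf. The entries of the first have degree at most $1$ in it, and its minors of size greater than $u$ vanish. So $P(f)$ has degree at most $u$ in every leaf, and $E$ has degree at most $u-\mu\le u/5$ in every leaf. This bounds the multiplicity of each prime factor of $E$ that involves $\ba$.

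There are no other prime factors. Indeed, a non-constant factor in $\K[\bx]$ would have a zero $\xi$ with $(\xi_1,\xi_2,\xi_3)\ne0$, since a hypersurface does not lie in a subspace of codimension three. Then $P(f)(\xi)$ would vanish for all formulas, contrary to Lemma \ref{lem:additive}.
\end{proof}

\subsection{The polynomial $\Theta$}

Let $\Theta$ be the product of the following polynomials in $\ba$. We check that each is non-zero.
\begin{enumerate}
\item[(a)] $P(f)(e_1)$. It is non-zero by definition.
\item[(b)] If $\delta\ge2$, for each $g=g_{ij}$, the resultant of the three partial derivatives of $\overline g$. Here $g$ is an addition gate of fan-in at least $2$. Since $x_1^\delta+x_2^\delta$ splits into linear forms over $\K$, we can specialize $g$ to $x_1^\delta+x_2^\delta+x_3^\delta$. For this form the resultant is non-zero.
\item[(c)] For each pair $g,g'$ of distinct members of $\{g_{ij}\}$, the resultant of their restrictions to the variables $x_1,x_2$. It is non-zero for $g=x_1^\delta$ and $g'=x_2^\delta$.
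\item[(d)] For each such pair inside one gate $T_i$, the resultant $\mathrm{Res}(\overline g,\overline{g'},\overline{Q(f)})$. The third form has degree $R'(d-D)\ge1$. Specialize $g=x_1^\delta$, $g'=x_2^\delta$, and a third child of $T_i$ to $0$. Then $T_i=0$, and the only common projective zero of $\overline g,\overline{g'}$ is $(0:0:1)$. By Lemma \ref{lem:additive}, the other $k-1$ gates can be chosen so that $Q(f)(e_3)\ne0$.
\item[(e)] One non-zero coefficient of the discriminant $\mathrm{disc}_{x_1}(E_0)$, viewed as a polynomial in $x_2,\ldots,x_n$. Here $E_0$ is the product of the distinct prime factors of $E$ that involve $\bx$. We omit this item if there are none.

To see that the discriminant is non-zero, note that $P(f)$ is homogeneous in $\bx$ and non-zero at $e_1$. The same then holds for its factors, so each prime factor of $E_0$ has positive degree in $x_1$. By Gauss's lemma these factors are distinct irreducible polynomials in $x_1$ over $\K(\ba,x_2,\ldots,x_n)$. They have degree at most $Rd$, so they are separable by our assumption on the characteristic.
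\end{enumerate}
There are $O((km)^2)$ factors, each of degree $(Rd)^{O(1)}$, and $km\le Rd$. So $\deg\Theta=(Rd)^{O(1)}$. Now fix leaf coefficients with $\Theta\ne0$.

\paragraph{Proof of Part 1:} By (a) and Lemma \ref{lem:generic}, all $g_{ij}$ are non-zero at $e_1$. If $\delta=1$ they are irreducible. If $\delta\ge2$, then by (b) each $\overline{g_{ij}}$ defines a smooth plane curve, so it is absolutely irreducible, and hence so is $g_{ij}$. By (c) no two are proportional. If the $T_i$ were dependent, $f$ would be a linear combination of $k-1$ of them. Then $M(f)$ would have rank at most $(k-1)u<R$, contrary to (a).

\paragraph{Proof of Part 2:} By (a), the specialization of $E_0$ keeps its degree in $x_1$, and all its non-constant factors involve $x_1$. By (e) it is squarefree. By Lemma \ref{lem:generic}, the specialization of $E$ divides that of $E_0^{\lfloor u/5\rfloor}$. So each $g_{ij}$ has multiplicity at least $0.8u$ in $P(f)$, and every other irreducible factor has multiplicity at most $0.2u$.

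\paragraph{Proof of Part 3:} If $g,g'$ lie in the same gate, then (d) excludes a common zero. Suppose they lie in different gates. The plane curves $\overline g=0$ and $\overline{g'}=0$ meet. At a common point two gates vanish, so by Lemma \ref{lem:drop} the rank of $M(f)$ there is at most $(k-1.8)u<R'$. Hence $Q(f)$ vanishes at that point. \qed

\section{Proof of Proposition \ref{prop:frames}}

Let $\tau=(\sqrt5-1)/2$ and $\sigma_j=\log_nw_j\in(0,c]$. For a parameter $\alpha\in(0,1/2]$, we use row blocks of size $\lceil n^\alpha\rceil$ and column blocks of size $\lceil n^{\tau\alpha}\rceil$. The \emph{type} of $B\subset[D]$ is the pair $(p,q)\in\N^2$ counting its row and column blocks. We apply functions on $\N^2$ to sets through their types. Put
\[
\Phi(p,q)=\alpha\min(p,\tau q).
\]
Define $h_0=0$. For $j\ge1$ define $h_j(0)=0$ and, for $z\ne0$,
\begin{equation}\label{eq:rec}
\tilde h_j(z)=\min\big(\Phi(z),\,h_{j-1}(z)+\sigma_j\big),\qquad
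h_j(z)=\max_{z=z_1+\cdots+z_l}\ \sum_{i=1}^l\tilde h_j(z_i).
\end{equation}
The maximum is over all decompositions into non-zero elements of $\N^2$. Each $h_j$ is superadditive. So is $\Phi$, and it follows that $h_{j-1}\le h_j\le\Phi$.

We write $A\lesssim A'$ if $A\le C'A'$ for a constant $C'$ depending only on $D$ and $\Delta$, and $A\asymp A'$ if this holds in both directions. For example, $N(B)\asymp n^{\Phi(B)}$.

\begin{lemma}\label{lem:ranks}
Suppose $\mathrm{char}(\F)$ is $0$ or larger than $D$, and $w_j\ge D^2$ for odd $j$. Then $r_j(B)\lesssim n^{h_j(B)}$ for all $j$ and $B$, and $r_j(B)\asymp n^{h_j(B)}$ for odd $j$.
\end{lemma}

\begin{lemma}\label{lem:corner}
There are $D_0$ and $\kappa>0$, depending only on $c$ and $J$, with the following property. For all $\sigma_1,\ldots,\sigma_J\in(0,c]$ there are $\alpha\in(0,1/2]$ and $z=(p,q)\in\N^2$ with $p+q\le D_0$ such that
\begin{enumerate}
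\item $h_J(z)\le\Phi(z)-2c-1$, and
\item $h_{J-1}(y)+h_J(z-y)\le h_J(z)-\min(\sigma_J,\kappa)$ whenever $y,z-y\in\N^2$ and $y\ne0$.
\end{enumerate}
\end{lemma}

\paragraph{Proof of Proposition \ref{prop:frames} using Lemmas \ref{lem:ranks} and \ref{lem:corner}:} Take $\alpha$ and $z$ from Lemma \ref{lem:corner}, and take a frame of type $z$. It uses at most $D_0\lceil\sqrt n\rceil\le n-3$ variables for large $n$. Let $m_0\ge D_0^2$. Lemma \ref{lem:ranks} gives $u\asymp n^{h_J(z)}$, so $u\ge1$. Together with Lemma \ref{lem:corner} it gives
\[
\frac{u'}{u}\lesssim n^{-\min(\sigma_J,\kappa)}=\max\Big(\frac1m,\,n^{-\kappa}\Big),\qquad
\frac{k^2u}{N}\lesssim n^{2c+h_J(z)-\Phi(z)}\le\frac1n .
\]
The implied constants are bounded in terms of $D_0$ and $\Delta$. So both ratios are at most $1/10$ when $m_0$ and $n_0$ are large enough. \qed

\medskip
Lemma \ref{lem:corner} concerns only the recursion \eqref{eq:rec}, and is proved in Appendix \ref{app:corner}. We now prove Lemma \ref{lem:ranks}. The case $B=\emptyset$ is trivial. Any product of $D+1$ elements of $\A$ without constant term is zero. So the series for $\exp$ and $\log$, truncated at degree $D$, satisfy their usual identities in $\A$.

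\subsection{The upper bound in Lemma \ref{lem:ranks}}

This is a form of the argument of \cite{LST21}, including the use of power sums from \cite{SW01}. We induct on $j$. For $j=0$ all ranks are at most $1$. For even $j$,
\[
r_j(B)\le\min\big(N(B),\,w_jr_{j-1}(B)\big)\lesssim n^{\tilde h_j(B)}\le n^{h_j(B)}.
\]

For odd $j$, let $Y=Y_1\cdots Y_{w_j}$ with $Y_i\in\X_{j-1}$. A rank bound is a closed condition on the jets of the leaves, and the constant terms of the $Y_i$ are generically non-zero. After scaling we may therefore assume that they are all $1$. The $V_B$-component of $\log Y_i$ is a linear combination of the products $(Y_i)_{B_1}\cdots(Y_i)_{B_l}$ over the partitions of $B$. By induction and superadditivity, its rank is $\lesssim n^{h_{j-1}(B)}$. Hence $L=\sum_i\log Y_i$ satisfies
\[
\rk L_B\lesssim\min\big(N(B),\,w_jn^{h_{j-1}(B)}\big)\asymp n^{\tilde h_j(B)}.
\]
Finally $Y=\exp L$, so $Y_B$ is the sum of the products $L_{B_1}\cdots L_{B_l}$ over the partitions of $B$. Its rank is $\lesssim n^{h_j(B)}$.

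\subsection{The lower bound in Lemma \ref{lem:ranks}}

\begin{claim}
For every $j$ and every non-empty $B$, there are a partition $B=B_1\sqcup\cdots\sqcup B_l$ into non-empty sets and elements $Z_i\in V_{B_i}$ such that $\prod_i\rk Z_i\gtrsim n^{h_j(B)}$ and the following holds.
\begin{enumerate}
\item If $j$ is odd, then $\prod_i(1+Z_i)\in\X_j$.
\item If $j$ is even, then $\psi(Z_1+\cdots+Z_l)\in\X_j$ for some $\psi\in\K[t]$ such that $\psi(0)=1$ and the coefficient of $t^l$ in $\log\psi$ is non-zero.
\end{enumerate}
\end{claim}

The $V_B$-component of $\prod_i(1+Z_i)$ is $Z_1\cdots Z_l$. So the claim gives the lower bound.

\begin{proof}
We induct on $j$, using Lemma \ref{lem:jets}(1) freely. Unused inputs of a gate are filled with $0$ or $1$. For $j=0$, take the partition into singletons, any non-zero $Z_i$, and $\psi=1+t$.

\emph{Odd $j$.} Fix a non-empty set $B'$. Take $Z_1,\ldots,Z_l$ and $\psi$ from the claim for $j-1$ and $B'$, and put $W=\sum_iZ_i$. Since $Z_i^2=0$, we have $W^l=l!\,Z_1\cdots Z_l$ and $W^{l+1}=0$. Scaling one block in each part shows that $\psi(\zeta W)\in\X_{j-1}$ for every $\zeta\in\K$. Let $\beta\ne0$ be the coefficient of $t^l$ in $\log\psi$. Multiplying over the $l$-th roots of unity gives
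\[
\prod_{\zeta^l=1}\psi(\zeta W)=\exp(l\beta W^l)=1+Z,\qquad Z=l\beta\,l!\,Z_1\cdots Z_l\in V_{B'} .
\]
So $1+Z$ is a product of at most $D$ elements of $\X_{j-1}$, and $\rk Z\gtrsim n^{h_{j-1}(B')}$. The same holds for each translate of $Z$. Also $\prod_i(1+\gamma_iZ)=1+\sum_i\gamma_iZ$, because $V_{B'}V_{B'}=0$.

Apply Lemma \ref{lem:translates} with $v=\lfloor w_j/D^2\rfloor$. We obtain $Z'\in V_{B'}$ of rank $\gtrsim n^{\tilde h_j(B')}$ such that $1+Z'$ is a product of at most $Dv$ elements of $\X_{j-1}$. Do this for each part $B'$ of a partition of $B$ attaining the maximum in \eqref{eq:rec}, and multiply. At most $D^2v\le w_j$ factors are used.

\emph{Even $j$ with $w_j>D2^D$.} Fix a non-empty $B'$, and take $Z_1,\ldots,Z_l$ from the claim for $j-1$ and $B'$. For $I\subset[l]$, mapping suitable blocks to zero shows that $\prod_{i\in I}(1+Z_i)\in\X_{j-1}$. Therefore
\[
Z=Z_1\cdots Z_l=\sum_{I\subset[l]}(-1)^{l-|I|}\prod_{i\in I}(1+Z_i)
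\]
is a sum of at most $2^D$ elements of $\X_{j-1}$, and so is each of its translates. Apply Lemma \ref{lem:translates} with $v=\lfloor(w_j-1)/(D2^D)\rfloor$. We obtain an element of $V_{B'}$ of rank $\gtrsim n^{\tilde h_j(B')}$ that is a sum of at most $2^Dv$ elements of $\X_{j-1}$. Do this for each part of a maximizing partition of $B$, add the results, and add $1$. At most $w_j$ summands are used, so the claim holds with $\psi=1+t$.

\emph{Even $j$ with $2\le w_j\le D2^D$.} Here $n^{h_j(B)}\le w_j^D\,n^{h_{j-1}(B)}\lesssim n^{h_{j-1}(B)}$. So we may keep the $Z_i$ given by the claim for $j-1$ and $B$. We have $\exp(\sum_iZ_i)=\prod_i(1+Z_i)\in\X_{j-1}$. Put $\psi(t)=(1-\eta)+\eta\exp(t)$, with the exponential truncated. Then $\psi(\sum_iZ_i)\in\X_j$ for every $\eta\in\K$. The coefficient of $t^l$ in $\log\psi$ is a polynomial in $\eta$ with leading term $(-1)^{l-1}\eta^l/l$. Hence it is non-zero for some $\eta$.
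\end{proof}

\begin{thebibliography}{AGKST22}

\bibitem[AGKST22]{AGKST22} P. Amireddy, A. Garg, N. Kayal, C. Saha and B. Thankey. Low-depth arithmetic circuit lower bounds via shifted partials. arXiv:2211.07691, 2022.

\bibitem[BGKS22]{BGKS22} V. Bhargava, A. Garg, N. Kayal and C. Saha. Learning generalized depth three arithmetic circuits in the non-degenerate case. In \emph{APPROX/RANDOM}, 21:1--21:22, 2022.

\bibitem[CLO05]{CLO05} D. Cox, J. Little and D. O'Shea. \emph{Using Algebraic Geometry}. Second edition, Springer, 2005.

\bibitem[GKQ14]{GKQ14} A. Gupta, N. Kayal and Y. Qiao. Random arithmetic formulas can be reconstructed efficiently. \emph{Computational Complexity} 23, 2014.

\bibitem[GKS20]{GKS20} A. Garg, N. Kayal and C. Saha. Learning sums of powers of low-degree polynomials in the non-degenerate case. In \emph{FOCS}, 2020. arXiv:2004.06898.

\bibitem[GST23]{GST23} N. Gupta, C. Saha and B. Thankey. Equivalence test for read-once arithmetic formulas. In \emph{SODA}, 4205--4272, 2023.

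\bibitem[H{\aa}s90]{Has90} J. H{\aa}stad. Tensor rank is NP-complete. \emph{Journal of Algorithms} 11, 1990.

\bibitem[J\v{S}26]{JS26} U. Jezernik and \v{S}. \v{S}penko. Additive diameters and covering complexity of irreducible representations. arXiv:2609.03882, 2026.

\bibitem[Kay11]{Kay11} N. Kayal. Efficient algorithms for some special cases of the polynomial equivalence problem. In \emph{SODA}, 2011.

\bibitem[KS09]{KS09} Z. Karnin and A. Shpilka. Reconstruction of generalized depth-3 arithmetic circuits with bounded top fan-in. In \emph{CCC}, 2009.

\bibitem[KS19]{KS19} N. Kayal and C. Saha. Reconstruction of non-degenerate homogeneous depth three circuits. In \emph{STOC}, 2019. ECCC TR18-191.

\bibitem[KT90]{KT90} E. Kaltofen and B. Trager. Computing with polynomials given by black boxes for their evaluations: greatest common divisors, factorization, separation of numerators and denominators. \emph{Journal of Symbolic Computation} 9, 1990.

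\bibitem[LST21]{LST21} N. Limaye, S. Srinivasan and S. Tavenas. Superpolynomial lower bounds against low-depth algebraic circuits. In \emph{FOCS}, 2021.

\bibitem[NW97]{NW97} N. Nisan and A. Wigderson. Lower bounds on arithmetic circuits via partial derivatives. \emph{Computational Complexity} 6, 1997.

\bibitem[Sch80]{Sch80} J. Schwartz. Fast probabilistic algorithms for verification of polynomial identities. \emph{Journal of the ACM} 27, 1980.

\bibitem[Shp09]{Shp09} A. Shpilka. Interpolation of depth-3 arithmetic circuits with two multiplication gates. \emph{SIAM Journal on Computing} 38, 2009.

\bibitem[Sin22]{Sin22} G. Sinha. Efficient reconstruction of depth three arithmetic circuits with top fan-in two. In \emph{ITCS}, 2022. arXiv:2103.07445.

\bibitem[SS25]{SS25} S. Saraf and D. Shringi. Reconstruction of depth 3 arithmetic circuits with top fan-in 3. In \emph{CCC}, 2025.

\bibitem[SSV25]{SSV25} S. Saraf, D. Shringi and N. Varadarajan. Reconstruction of depth-3 arithmetic circuits with constant top fan-in. ECCC TR25-222, 2025.

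\bibitem[SW01]{SW01} A. Shpilka and A. Wigderson. Depth-3 arithmetic circuits over fields of characteristic zero. \emph{Computational Complexity} 10, 2001.

\bibitem[VZ26]{VZ26} P. Vrana and J. Zuiddam. The asymptotic spectrum of tensors is connected. arXiv:2611.34664, 2026.

\bibitem[Zip79]{Zip79} R. Zippel. Probabilistic algorithms for sparse polynomials. In \emph{EUROSAM}, 1979.

\end{thebibliography}

\appendix

\section{Proof of Lemma \ref{lem:translates}}\label{app:translates}

Let $V$ be the tensor product of the $V_s$ over the row blocks in $B$, or over the column blocks in $B$. The group $\Gamma$ is an irreducible variety and acts irreducibly on $V$. Fix a subspace $U\subset V$. For a subspace $W\subset V$, put
\[
\phi(W)=\min_{\gamma\in\Gamma}\dim(\gamma U\cap W).
\]
The minimum is attained on a dense open subset of $\Gamma$. We show by a standard uncrossing argument that
\begin{equation}\label{eq:meet}
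\phi(W)\le\frac{\dim U\,\dim W}{\dim V}.
\end{equation}
The function $\phi$ is $\Gamma$-invariant. Choosing one $\gamma$ that is generic for the four subspaces involved gives
\[
\phi(W+W')+\phi(W\cap W')\ge\phi(W)+\phi(W').
\]
Let $\rho$ be the maximum of $\phi(W)/\dim W$ over $W\ne0$. By the last inequality, the subspaces with $\phi(W)=\rho\dim W$ are closed under sums. The largest of them is non-zero and $\Gamma$-invariant, so it is $V$. Hence $\rho=\dim U/\dim V$, which proves \eqref{eq:meet}.

Now take factorizations $A=A_1A_2$ and $\gamma Z=Z_1Z_2$ with inner dimensions $\rk A$ and $\rk Z$. Sylvester's rank inequality, applied to $A+\gamma Z=\begin{pmatrix}A_1&Z_1\end{pmatrix}\binom{A_2}{Z_2}$, gives
\[
\rk(A+\gamma Z)\ge\rk A+\rk Z-\dim(\mathrm{col}\,A\cap\mathrm{col}\,\gamma Z)-\dim(\mathrm{row}\,A\cap\mathrm{row}\,\gamma Z).
\]
For generic $\gamma$, \eqref{eq:meet} bounds each of the two intersections by $\rk A\cdot\rk Z/N(B)$. This proves the first statement.

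For the second, start from $A=0$ and add translates until either $\rk A\ge N(B)/4$ or $v$ translates have been used. Each step increases the rank by at least $\frac12\rk Z$. \qed

\section{Proof of Lemma \ref{lem:corner}}\label{app:corner}

\subsection{Solving the recursion}

Let $v_0=(1,0)$, $v_1=(0,1)$ and $v_{i+2}=v_i+v_{i+1}$. Each pair $v_i,v_{i+1}$ is a basis of $\mathbb Z^2$. Let $\mathcal C_i$ be the cone it spans, so that $\mathcal C_{i+1}\subset\mathcal C_i$. Let $\lambda_i$ be the linear function that agrees with $\Phi$ at $v_i$ and $v_{i+1}$.

Since $\tau^2=1-\tau$, the form $p-\tau q$ takes the value $(-\tau)^i$ at $v_i$. Also $\Phi(p,q)=\frac\alpha2(p+\tau q-|p-\tau q|)$. It follows that, for all real $a,a'$,
\begin{equation}\label{eq:phi}
\Phi(z)=\lambda_i(z)+\alpha\min(a\tau^i,a'\tau^{i+1})\qquad\text{when }z=av_i+a'v_{i+1}.
\end{equation}
In particular $\Phi(v_{i+2})-\lambda_i(v_{i+2})=\alpha\tau^{i+1}$. For $0\le\theta<\alpha\tau^{i+1}$ define, in the same coordinates,
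\[
H_{i,\theta}(z)=\min\big(\Phi(z),\ \lambda_i(z)+\theta\min(a,a')\big).
\]
This function is concave and positively homogeneous, hence superadditive. By \eqref{eq:phi} it equals $\Phi$ when $\min(a,a')\le0$, and it equals the second expression on $\mathcal C_i$. So it is linear on the cone spanned by $v_i,v_{i+2}$, and also on $\mathcal C_{i+1}$.

We say that a superadditive function $h$ on $\N^2$ with $h(0)=0$ has \emph{state} $(i,\theta)$ if
\[
h\le H_{i,\theta},\qquad h(v_l)=\Phi(v_l)\ \text{ for all }l\le i+1,\qquad h(v_{i+2})=\lambda_i(v_{i+2})+\theta .
\]
This has two consequences.
\begin{enumerate}
\item[(S1)] $h=H_{i,\theta}$ at all lattice points of $\mathcal C_i$. Indeed, such a point is a non-negative integer combination of $v_{i+2}$ and one of $v_i,v_{i+1}$, so superadditivity gives $h\ge H_{i,\theta}$ there.
\item[(S2)] For $l>i$ we have $h\le\lambda_l$ on $\mathcal C_l\cap\N^2$. Indeed, $H_{i,\theta}$ is linear on $\mathcal C_l$ and is at most $\Phi$ at its two generators.
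\end{enumerate}
The function $h_0$ has state $(0,0)$, since $\lambda_0=0$.

\begin{claim}\label{claim:step}
Suppose $h_{j-1}$ has state $(i,\theta)$. Let $l$ be the least index $l\ge i$ with $h_{j-1}(v_{l+2})+\sigma_j<\Phi(v_{l+2})$. This index exists and is bounded in terms of $i$ and $c/\alpha$. The function $h_j$ has state $(l,\theta')$, where
\[
\theta'=\max\big(0,\ h_{j-1}(v_{l+2})+\sigma_j-\lambda_l(v_{l+2})\big).
\]
\end{claim}
\begin{proof}
For $s>i$ write $v_{s+2}=av_{i+1}+a'v_{i+2}$. Here $a,a'$ are consecutive Fibonacci numbers, which depend only on $s-i$ and tend to infinity with it. By (S2) and \eqref{eq:phi},
\[
\Phi(v_{s+2})-h_{j-1}(v_{s+2})\ge\alpha\tau^{i+2}\min(a,a').
\]
This eventually exceeds $c$, which gives the existence of $l$ and the bound on it. The choice of $l$ gives $\theta'<\alpha\tau^{l+1}$.

We have $h_j(v_s)=\Phi(v_s)$ for $s\le i+1$, because $h_{j-1}\le h_j\le\Phi$. For $i+2\le s\le l+1$ the same holds by the minimality of $l$. Next, $h_j(v_{l+2})$ is at least $h_j(v_l)+h_j(v_{l+1})=\lambda_l(v_{l+2})$, and at least $\tilde h_j(v_{l+2})=h_{j-1}(v_{l+2})+\sigma_j$. So $h_j(v_{l+2})\ge\lambda_l(v_{l+2})+\theta'$.

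It remains to prove $h_j\le H'$, where $H'=H_{l,\theta'}$. Since $H'$ is superadditive, it suffices to prove $\tilde h_j\le H'$. Let $z=av_l+a'v_{l+1}\in\N^2$ be non-zero. If $\min(a,a')\le0$, then $H'(z)=\Phi(z)$ and we are done. Otherwise $z=sv_{l+2}+s'v$ with integers $s\ge1$, $s'\ge0$ and $v\in\{v_l,v_{l+1}\}$. Both $H_{i,\theta}$ and $H'$ are linear on the cone spanned by $v_{l+2}$ and $v$. Using (S1) and $s\ge1$, we get
\[
h_{j-1}(z)+\sigma_j\le s\big(h_{j-1}(v_{l+2})+\sigma_j\big)+s'\Phi(v)\le sH'(v_{l+2})+s'H'(v)=H'(z).\qedhere
\]
\end{proof}

\subsection{Choosing $\alpha$}

\begin{claim}\label{claim:alpha}
There are $i_0$ and $\kappa>0$, depending only on $c$ and $J$, such that for some $\alpha\in(0,1/2]$ the state $(i,\theta)$ of $h_J$ given by Claim \ref{claim:step} satisfies
\[
i\le i_0,\qquad\theta\ge\min(\sigma_J,\kappa),\qquad\Phi(v_{i+2})-h_J(v_{i+2})\ge\kappa .
\]
\end{claim}
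\begin{proof}
Suppose first that $\sum_j\sigma_j\le\tau/4$. Take $\alpha=1/2$, so that $\Phi(v_2)=\tau/2$. By Claim \ref{claim:step}, each $h_j$ has state $(0,\sigma_1+\cdots+\sigma_j)$. The required bounds hold for any $\kappa\le\tau/4$.

Now suppose that $\sum_j\sigma_j>\tau/4$. Let $i$ be one more than the index of the state of $h_J$ at $\alpha=1/2$. By Claim \ref{claim:step}, $i$ is bounded in terms of $c$ and $J$. Keep $i$ fixed, let $\alpha$ vary, and consider
\[
\omega(\alpha)=\frac{\Phi(v_{i+2})-h_J(v_{i+2})}{\alpha\tau^{i+1}} .
\]
By \eqref{eq:rec} this function is continuous. If the state of $h_J$ at $\alpha$ has index less than $i$, then $\omega(\alpha)\ge1$ by (S2). If it has index greater than $i$, then $\omega(\alpha)=0$. In particular $\omega(1/2)\ge1$.

Some $\sigma_j$ exceeds $\tau/(4J)$. So if $\Phi(v_{i+2})\le\tau/(4J)$, then $\tilde h_j(v_{i+2})=\Phi(v_{i+2})$ for that $j$, and $\omega(\alpha)=0$. This holds for all $\alpha\le\alpha_0$, where $\alpha_0>0$ depends only on $c$ and $J$. By continuity, $\omega(\alpha)=1/2$ for some $\alpha\in(\alpha_0,1/2)$. At this $\alpha$ the state has index exactly $i$, and
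\[
\theta=\Phi(v_{i+2})-h_J(v_{i+2})=\tfrac12\alpha\tau^{i+1}.
\]
This quantity is bounded below in terms of $c$ and $J$.
\end{proof}

\subsection{Choosing the type}

Take $\alpha$ and $(i,\theta)$ from Claim \ref{claim:alpha}. Put $t=\lceil(2c+1)/\kappa\rceil$ and $z=tv_{i+2}$. The coordinates of $z$ are bounded in terms of $c$ and $J$. By (S1),
\[
h_J(z)=t\,h_J(v_{i+2})=\lambda_i(z)+t\theta .
\]
Hence $\Phi(z)-h_J(z)\ge t\kappa\ge2c+1$, which is Part 1 of Lemma \ref{lem:corner}.

For Part 2, write $y=av_i+a'v_{i+1}$ with integers $a,a'$. If $a\ne a'$, then $h_{J-1}\le h_J\le H_{i,\theta}$ gives
\[
h_{J-1}(y)+h_J(z-y)\le\lambda_i(z)+\theta\big(\min(a,a')+t-\max(a,a')\big)\le h_J(z)-\theta ,
\]
and $\theta\ge\min(\sigma_J,\kappa)$.

If $a=a'$, then $y=av_{i+2}$ with $1\le a\le t$. Since $\tilde h_J(v_{i+2})\le h_J(v_{i+2})<\Phi(v_{i+2})$, we have $h_{J-1}(v_{i+2})+\sigma_J\le h_J(v_{i+2})$. The state of $h_{J-1}$ has index at most $i$. So by (S1), both $h_{J-1}$ and $h_J$ are linear on the multiples of $v_{i+2}$. Therefore
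\[
h_{J-1}(y)+h_J(z-y)\le a\big(h_J(v_{i+2})-\sigma_J\big)+(t-a)h_J(v_{i+2})\le h_J(z)-\sigma_J .
\]
This proves Part 2. \qed

\end{document}
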